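\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[textheight=220mm,textwidth=150mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\F{{\mathbb F}}\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}\def\O{{\cal O}}\def\LL{{\cal L}}\def\HH{{\cal H}}\def\BB{{\cal B}}
\def\NS{{\rm NS}}\def\Br{{\rm Br}}\def\Aut{{\rm Aut}}\def\UU{{\rm U}}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}\def\PSL{{\rm PSL}}\def\PGL{{\rm PGL}}
\def\discr{{\rm discr}}\def\ov{\overline}\def\e{\varepsilon}

\title{Weak weak approximation on K3 surfaces\\ of large Picard rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a K3 surface over a number field, of geometric Picard rank at least 14, satisfies weak approximation outside a finite set of places over every sufficiently large number field, unless its N\'eron--Severi lattice belongs to a finite list. This covers all but finitely many singular K3 surfaces, and all Kummer surfaces outside finitely many lattices. The proof rests on a description of the orbits of a group of automorphisms over finite fields.
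\end{abstract}

\section{Introduction}

Let $X$ be a K3 surface over a number field $L$. A.N. Skorobogatov conjectured that $X(L)$ is dense in the Brauer--Manin set of $X$ \cite{Sk}. The group $\Br(X)$ is finite modulo constants \cite{SZ}. So, when $X(L)\neq\emptyset$, the conjecture predicts {\em weak weak approximation}: there is a finite set of places $S_0$ such that $X(L)$ is dense in $\prod_{w\notin S_0}X(L_w)$. The same problem underlies the arithmetic of Enriques surfaces, whose rational points come from finitely many twists of their K3 covers. Work on the Brauer classes of these covers \cite{HS,SV} produces conditions that rational points must obey. This paper is about the converse problem of showing that there are no other conditions.

Rational points are potentially Zariski dense on elliptic K3 surfaces \cite{BT}. The Hilbert property, a consequence of weak weak approximation, holds for the Fermat quartic \cite{CZ17} and holds potentially for the K3 covers of Enriques surfaces \cite{GCM}. Density in the $p$-adic points was obtained for particular surfaces and primes by H.P.F. Swinnerton-Dyer \cite{SD} and R. Pannekoek \cite{Pa}. The closest earlier work is that of A. Konstantinou, G. Navone and H. Spencer \cite{KNS} on the Kummer surface of $E\times E$, where $E$ is a non-CM elliptic curve over $\Q$ or $y^2=x^3-x$. Depending on $E$, they prove density at each large prime separately, or simultaneous density at a certain infinite set of primes. Our main result gives simultaneous density at all but finitely many places.

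\medskip

\noindent{\bf Theorem A}. {\em There is an absolute constant $D_0$ with the following property. Let $X$ be a K3 surface over a number field such that $\NS(X_{\ov\Q})$ has rank at least $14$ and discriminant at least $D_0$ in absolute value. Then the ground field has a finite extension $K$ such that $X$ satisfies weak weak approximation over every finite extension $L$ of $K$.}

\medskip

The hypothesis concerns only the lattice, so the theorem applies to infinitely many families of each dimension up to 6. If such an $X$ covers an Enriques surface $Y$, it follows that every point of $\prod_{w\notin S_0}Y(L_w)$ that lifts to $X$ is a limit of points of $Y(L)$. For the three kinds of surfaces studied in \cite{SV} we obtain

\medskip

\noindent{\bf Corollary B}. {\em The conclusion of Theorem A holds for

\smallskip

{\rm (i)} all but finitely many K3 surfaces of Picard rank $20$, up to $\ov\Q$-isomorphism;

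{\rm (ii)} the Kummer surface of any abelian surface $A$ with $|\discr\,\NS(A_{\ov\Q})|\geq D_0$;

{\rm (iii)} infinitely many K3 surfaces admitting a dominant rational map to any given K3 surface over $\ov\Q$ of Picard rank at least $14$.}

\medskip

The points we use come from one rational curve, by automorphisms and by multiplication maps of elliptic fibrations. The main input is the following statement, in which $\F_v$ is the residue field at $v$.

\medskip

\noindent{\bf Theorem C}. {\em For $X$ as in Theorem A there are a model of $X_{\ov\Q}$ over a number field $K_0$, a finitely generated group $G$ of its automorphisms, and a finite closed subset $Z$ with the following property. Fix $\nu\geq1$. Let $v$ be a place of $K_0$ above a sufficiently large prime $p$, and let $\F_q\supset\F_v$ with $q\leq p^\nu$. Then $G$ acts transitively on the points of $(X\setminus Z)(\F_q)$ that generate $\F_q$ over $\F_v$.}

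\medskip

Several ideas are borrowed. The combination of Stepanov's method for small orbits with Weil's bounds for large ones follows the work of J. Bourgain, A. Gamburd and P. Sarnak on the Markoff surface \cite{BGS}. The use of alternating groups to pass to several primes follows C. Meiri and D. Puder \cite{MP}. Lemmas \ref{count} (i) and \ref{full} adapt arguments of R. Gupta and M.R. Murty \cite{GM}. Bounds of Stepanov type such as \cite{HBK,CZ13} apply to subgroups of size at most about $p$, which does not suffice at places of degree greater than one. Proposition \ref{step} has no such restriction: it shows that the bound can fail only because of a Frobenius structure.

We say nothing about the places in $S_0$, so Skorobogatov's conjecture itself remains open for these surfaces. The method does not reach small Picard ranks, in particular the K3 cover of a general Enriques surface. The classification of finite simple groups is used through \cite{LS}.

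Section \ref{geom} constructs the fibrations, and Section \ref{stepanov} contains the Stepanov argument. Theorem C is proved in Section \ref{orbits} and refined in Section \ref{alt}. Theorem A and Corollary B are proved in Section \ref{approx}.

\section{Lattices and genus one fibrations}\label{geom}

In this section $X$ is a K3 surface over $\ov\Q$ of Picard rank $\rho\geq14$, and $\UU$ is the hyperbolic plane.

\begin{prop}\label{lattice}
There is a constant $D_0>256$ such that if $|\discr\,\NS(X)|\geq D_0$, then $\NS(X)\cong\UU\oplus W(-1)$, where $W$ is positive definite and its non-zero vectors of norm at most $8$ are $\pm a,\pm u$, with $|a|^2=4$, $|u|^2=8$ and $a\perp u$.
\end{prop}
{\em Proof.} The discriminant group has at most $22-\rho\leq8$ generators. By \cite[Cor.~1.13.3, 1.13.5]{N} we have $\NS(X)\cong\UU\oplus W(-1)$, and $W$ can be replaced by any lattice in its genus. For each prime $p$ write $W\otimes\Z_p=V\oplus V'$, with $V$ unimodular of rank 4 and $V'$ of rank at least 8. The lattice $V$ is the sum of a hyperbolic plane and a binary lattice representing 2, so it contains orthogonal vectors of norms 4 and 8. Adding to them a basis of a primitive totally isotropic sublattice of $V'$ of rank 2, we obtain a primitive embedding of $W_0=\langle4\rangle\oplus\langle8\rangle$ over $\Z_p$. Hence we can assume that $W_0$ is a primitive sublattice of $W$.

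Its orthogonal complement $W_1$ has rank between 10 and 16 and determinant $d\geq\det(W)/32$. Gluing to $W_0$ any lattice in the genus of $W_1$ gives a lattice in the genus of $W$. By Siegel's formula, the mean number of vectors of norm $m\leq512$ in the genus of $W_1$ is $O(d^{-1/2}\prod_p\alpha_p)$, where $\alpha_p$ is the local density. We have $\alpha_p=1+O(p^{-2})$ for $p\nmid2md$. For all $p$ we have $\alpha_p\leq1/{\rm vol}(m\Z_p^{\times2})=O(1)$, because the density is constant on $m\Z_p^{\times2}$. So the mean is $O(d^{-1/3})$, and for large $d$ we can choose $W_1$ of minimum greater than 512. A vector of $W\setminus W_0$ has a non-zero projection to $\frac18W_1$, hence has norm greater than 8. $\Box$

\medskip

From now on we assume that $|\discr\,\NS(X)|\geq D_0$. Since $W$ has no roots, we can assume that $\UU$ is spanned by the fibre $e$ and the zero section $R$ of an elliptic fibration $\varphi$ with irreducible fibres. Its sections are $R_x=R+\frac12|x|^2e+x$ for $x\in W$.

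\begin{lem}\label{fib}
The classes $e'=2R+5e+a+u$, $e_1=R+R_u$ and $e_2=R+R_{-u}$ define genus one fibrations $\varphi'$, $\pi_1$ and $\pi_2$, and the following statements hold.

\smallskip

{\rm (i)} The fibres of $\varphi'$ are irreducible, $(e.e')=2$, and $R$, $R_a$ are disjoint sections of both $\varphi$ and $\varphi'$.

{\rm (ii)} The only reducible fibres of $\pi_1$ and $\pi_2$ are $R+R_u$ and $R+R_{-u}$.

{\rm (iii)} The fibrations $\varphi$, $\pi_1$, $\pi_2$ are not isotrivial.

{\rm (iv)} The surface $X_\C\setminus R$ is simply connected.

{\rm (v)} The group $\Aut(X)$ acts faithfully on $\NS(X)$.
\end{lem}
{\em Proof.} Each of the three classes is primitive, isotropic, and of the form $f=2R+ne+y$ with $y\in\{a+u,u,-u\}$. A $(-2)$-curve $\delta=jR+me+x$ has $j\geq1$ and
$$4j(\delta.f)=|jy-2x|^2-8.$$
For even $j$ the right hand side is positive unless $jy=2x$. This would force $j=2$ and $\delta\in f+\Z e$, which is incompatible with $(\delta^2)=-2$. For odd $j$ the right hand side is positive unless $y=\pm u$ and $jy-2x=\pm u$, when it is zero. Thus $f$ is nef. A component of a fibre has $j\leq(f.e)=2$, and (i) and (ii) follow.

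An isotrivial fibration has no multiplicative fibres. For $\pi_i$ this would make the Euler number of $X$ odd. For $\varphi$ it would give an automorphism of order 3 of the generic fibre, acting on $W$ without non-zero fixed vectors; but such an automorphism fixes $a$. This proves (iii).

The fundamental group in (iv) is normally generated by a loop around $R$, which contracts in a singular fibre of $\varphi$. Finally, suppose that $g\neq1$ acts trivially on $\NS(X)$. Then $g$ has finite order, fixes no non-zero vector of the transcendental lattice $T$, and acts trivially on $T^*/T$. Hence $|T^*/T|\leq\det(1-g|_T)\leq2^8$, a contradiction. $\Box$

\medskip

The map $(\varphi,\varphi')$ is a finite double cover of $\PP^1\times\PP^1$. Let $\iota$ be its involution. The ramification curve $\Delta$ is smooth and connected of genus 9.

Let $\Lambda\cong W$ be the group of translations of $\varphi$. The Mordell--Weil group of the Jacobian of $\pi_i$ acts on $X$ and has rank $\rho-3\geq11$. Let $\Lambda_i$ be a torsion-free subgroup of finite index that preserves $R$. Put
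$$\Gamma=\langle\Lambda_1,\Lambda_2\rangle,\qquad G=\langle\Gamma,\Lambda\rangle.$$
An element $\tau\in\Lambda_i$ acts on $\NS(X)$ by an Eichler transvection
\begin{equation}\label{eich}
y\mapsto y+(y.e_i)x_\tau-\big((y.x_\tau)+\tfrac12(x_\tau^2)(y.e_i)\big)e_i,
\end{equation}
where $\tau\mapsto x_\tau$ identifies $\Lambda_i\otimes\Q$ with $(\langle e_i,R\rangle^\perp/e_i)\otimes\Q$. The same formula holds for $\Lambda$ and $e$. In particular, the matrix of $\tau$ grows quadratically with $\tau$. A curve invariant under a translation of infinite order is vertical. Therefore {\em $R$ is the only irreducible curve invariant under subgroups of finite index in both $\Lambda_1$ and $\Lambda_2$}, and no curve is $G$-invariant.

Let $K_0$ be the fixed field of those $\sigma\in{\rm Gal}(\ov\Q/\Q)$ for which the natural identification $\NS(X)=\NS(X^\sigma)$ is induced by an isomorphism $X\cong X^\sigma$. This isomorphism is unique by (v). So $X$ descends to $K_0$, together with its automorphisms, $(-2)$-curves and fibrations. We use this model from now on.

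Throughout, $v$ is a place of $K_0$ above a sufficiently large prime $p$, and $k=\ov\F_v$. We keep the same notation for reductions. The fibrations have the same types of fibres over $k$, so the statements about invariant curves remain true. By (iv) and \cite[Exp.~XIII]{SGA}, $X_k\setminus R$ has no non-trivial connected \'etale cover of degree less than $p$. For a power $P$ of $p$ we write $X_k^{(P)}$ for the Frobenius twist, and $x^P$ for the image in it of a point $x$.

\begin{lem}\label{twist}
If an isomorphism $\gamma\colon X_k\to X_k^{(P)}$ sends each class of $\NS(X)$ to its twist, then $\F_v\subset\F_P$ and $\gamma$ is the identity.
\end{lem}
{\em Proof.} The surface $X_k^{(P)}$ is the reduction of one of the finitely many conjugates $X^\sigma$, where $\sigma$ lifts the $P$-th power map. The isomorphisms from $X$ to $X^\sigma$ that respect these classes form a scheme of finite type over a localised ring of integers. Its generic fibre is empty unless $\sigma$ fixes $K_0$, when it consists of the identity. The same is then true of almost all fibres. $\Box$

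\section{Stepanov's method and Frobenius}\label{stepanov}

\begin{prop}\label{step}
For $g\geq2$ and $c\geq1$ there is a constant $c_1$, independent of $p$, with the following property. Let $C$ be a smooth projective curve of genus $g$ over $k$. Let $A$ be a product of two elliptic curves, with product polarisation $\Theta$. Let $f\colon C\to A$ and $M\geq1$ be such that $\deg f^*\Theta\leq cM$, and $\deg(\theta f)\geq M$ for every homomorphism $\theta$ of $A$ onto an elliptic curve.

Suppose that $Y=f^{-1}(0)$ has more than $c_1M^{4/5}$ points. Then there are a power $P$ of $p$ with $1<P\leq c_1M^{6/5}$, a curve $C'$, and finite morphisms $\alpha\colon C\to C'$, $\beta\colon C^{(P)}\to C'$ of degree less than $g$, such that $\alpha(z)=\beta(z^P)$ for at least half of the points $z\in Y$.
\end{prop}
{\em Proof.} Since $|Y|\leq cM$, we can assume that $M$ is large. Put $B=\lfloor\e M^{1/5}\rfloor$, where $\e>0$ is small in terms of $g$. In $C\times A$ let $\Phi$ be the class of a fibre over $C$, let $C_f$ be the graph of $f$, and let $C_0=C\times\{0\}$. Every effective divisor on $C\times A$ is nef, since its horizontal components can be translated off any given point.

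\smallskip

{\em An auxiliary divisor.} Let $\LL=\O_C(\mathfrak a)\boxtimes\O_A(B\Theta)$ with $\deg\mathfrak a=B^2$, so that $h^0(\LL)\geq B^4/2$. Pull back sections along
$$C\times C\to C\times A,\qquad(x,y)\mapsto(y,f(y)-f(x)).$$
Vanishing to order $m$ along the diagonal imposes at most $\sum_{j<m}h^0(\mathfrak a+jK_C)\leq m(B^2+1+2gm)$ conditions. So some section $s\neq0$ satisfies them with $m\gg B^2$. Taking $x\in Y$, we see that $s|_{C_f}$ vanishes to order $m$ at each point of $Y$. The degree of $\LL$ on $C_f$ is at most $B^2+cBM$, so $s$ vanishes on $C_f$ if $c_1$ is large.

Let $\Sigma$ be a prime component of ${\rm div}(s)$ containing $C_f$. Both $\Sigma$ and $\LL-\Sigma$ are nef, hence
$$\Sigma^3\leq6B^4,\quad\Sigma^2\Theta\leq4B^3,\quad\Sigma^2\Phi\leq2B^2,\quad\Sigma\Theta\Phi\leq2B,$$
$$(\Sigma.C_0)\leq B^2,\qquad(\Sigma.C_f)\ll M^{6/5}.$$
As $\Sigma$ contains $Y\times\{0\}$ and $|Y|>B^2$, it contains $C_0$.

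\smallskip

{\em We claim that $\Sigma^3=0$.} Let $\Sigma'$ be the image of $\Sigma$ under $(x,y)\mapsto(x,y-f(x))$. If $\Sigma'$ is pulled back from $C^{(Q)}\times A$, where $Q$ is a power of $p$, then $Q$ divides $\Sigma^3$. Assume that $\Sigma^3\neq0$, take $Q\geq1$ maximal, and let $\Sigma''\subset C^{(Q)}\times A$ be the corresponding prime divisor.

The derivative of an equation of $\Sigma''$ along the first factor is a section of $\O(\Sigma'')\otimes\Omega^1_{C^{(Q)}}$ on $\Sigma''$. It is non-zero, by Cartier descent and the maximality of $Q$. It vanishes on $C^{(Q)}\times\{0\}$, because $\Sigma''$ contains this curve. Pulling back its divisor, we obtain an effective 1-cycle of class $\Sigma(\Sigma+(2g-2)Q\Phi)$ that contains $C_f$. Intersecting with $\Theta$ gives
$$M\leq4B^3+4gQB.$$
For small $\e$ this forces $Q>6B^4\geq\Sigma^3$, a contradiction.

\smallskip

{\em The fibres $\Sigma_x\subset A$ are translates of one ample curve.} Suppose that $\Sigma^2\Phi=0$. Then the $\Sigma_x$ are unions of fibres of a quotient map $\theta$ of $A$ by an elliptic curve. So $\Sigma$ is the inverse image of the graph of $\theta f$, and $(\Sigma.C_0)=\deg(\theta f)\geq M$, which is false. Thus the $\Sigma_x$ are ample.

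The intersection of $\Sigma$ with a general translate has a component $C_1$ dominating $C$, and $(\Sigma.C_1)=0$ because $\Sigma^3=0$. Each translate of $C_1$ is therefore contained in $\Sigma$ or disjoint from it. Let $\Sigma_1$ be the set of $y\in A$ with $C_1+y\subset\Sigma$. Then $\Sigma_x=y+\Sigma_1$ as sets, for all $(x,y)\in C_1$.

Let $H\subset A(k)$ be the finite stabiliser of $\Sigma_1$. The image of $C_1$ in $C\times A/H$ maps bijectively to $C$. Composing $A\to A/H$ with a power of Frobenius, we get an isogeny $\theta\colon A\to A'$ under which $C_1$ becomes the graph of a morphism $\psi\colon C\to A'$. Put $\Sigma_0=\theta(\Sigma_1)$. This is an irreducible ample curve, whose pullback under $(x,y)\mapsto\theta(y)-\psi(x)$ is a multiple of $\Sigma$. Its normalisation $\widetilde\Sigma_0$ has genus at least 2. Only $O(B^2)$ points of $\widetilde\Sigma_0$ lie above points with several branches, since $\Sigma_0$ is a Frobenius twist of $\Sigma_1/H$, which has arithmetic genus at most $B^2+1$.

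\smallskip

{\em Conclusion.} Since $\Sigma$ contains $C_0$ and $C_f$, the maps $-\psi$ and $\theta f-\psi$ lift to distinct morphisms $C\to\widetilde\Sigma_0$. A non-constant such morphism has separable degree less than $g$. The two maps to $\Sigma_0$ agree on $Y$, so the lifts agree at all but $O(B^2)$ points of $Y$. In particular, neither is constant.

Let $P\geq1$ be the ratio of their inseparable degrees. The ratio of their degrees is $(\Sigma.C_f)/(\Sigma.C_0)$, so $P\ll M^{6/5}$. Removing the common power of Frobenius gives $\alpha$ and $\beta$. Two distinct maps of bounded degree between curves of bounded genus agree at a bounded number of points, so $P>1$. $\Box$

\section{Orbits over finite fields}\label{orbits}

In this section and the next, implied constants do not depend on $v$ or on $\F_q\supset\F_v$.

\subsubsection*{Counting fibres}

Consider one of $\varphi,\pi_1,\pi_2$, with its group $\Lambda,\Lambda_1,\Lambda_2$. For a smooth fibre $F_t$ let $H_t$ be the finite group of translations induced on $F_t$. For $t\in\PP^1(\F_q)$ put $n_t=|F_t(\F_q)|$.

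\begin{lem}\label{count}
{\rm (i)} There are $O(M^{13/11})$ points $t\in\PP^1(k)$ with $|H_t|\leq M$.

{\rm (ii)} Each integer equals $n_t$ for $O_\e(q^{1/2+\e})$ values of $t$.

{\rm (iii)} Each prime $\ell$ divides $n_t$ for $O(q/\ell+q^{4/5})$ values of $t$.
\end{lem}
{\em Proof.} (i) Fix a subgroup of rank 11. By the pigeonhole principle, one of its $O(M)$ non-trivial elements $\tau$ of length $O(M^{1/11})$ acts trivially on $F_t$. Then $F_t$ meets $R_a\cap\tau(R_a)$, which has $O(M^{2/11})$ points by (\ref{eich}).

The $j$-map is non-constant of bounded degree, so for (ii) and (iii) it is enough to count elliptic curves over $\F_q$. Then (ii) follows from the class number formulae in \cite{Sch}. Howe \cite[Thm.~1.1]{Ho} bounds the number of curves of order divisible by $\ell$ by $O(q/\ell+\ell\sqrt q)$. This gives (iii) for $\ell\leq q^{1/4}$, and (ii) gives it for larger $\ell$. $\Box$

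\medskip

We call a smooth fibre of $\varphi$ over $\F_q$ {\em full} if $H_t=F_t(\F_q)$.

\begin{lem}\label{full}
The fibration $\varphi$ has at least $q/5$ full fibres. For a fixed prime $\ell$ and large $p$, the number $n_t$ lies in any given class modulo $\ell$ for $\gg_\ell q$ fibres of $\varphi$.
\end{lem}
{\em Proof.} Let $\ell\neq p$. The $j$-map has poles and they are simple, so it does not factor through $X_0(\ell)$. Thus the geometric monodromy on $\ell$-torsion is irreducible and contains a transvection, hence equals $\SL_2(\F_\ell)$. Chebotarev's theorem gives the second statement.

The section $a$ has height 4, the least possible, so it is not divisible by $\ell$ over $k$. As ${\rm H}^1(\SL_2(\F_\ell),\F_\ell^2)=0$, the monodromy on the affine plane $\ell^{-1}a$ is $\F_\ell^2\rtimes\SL_2(\F_\ell)$. The non-constant affine functions on this plane therefore form a geometrically connected tame cover of $\PP^1$, of genus $O(\ell^3)$.

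If $\ell$ divides $[F_t(\F_q):H_t]$, then some character of $F_t(\F_q)$ of order $\ell$ kills $a(t)$. By Kummer theory, at least $\ell(\ell-1)$ of these functions are then fixed by Frobenius at $t$. By Weil's bound this happens for at most $q/\ell(\ell-1)+O(\ell\sqrt q)$ values of $t$. Sum over $\ell\leq q^{1/5}$, using $\sum_\ell1/\ell(\ell-1)<0.78$, and Lemma \ref{count} (iii) for $\ell=p$. By Lemma \ref{count} (i) the index exceeds $q^{1/5}$ for only $o(q)$ values of $t$. $\Box$

\medskip

Let $\pi=\pi_i$, and let $\psi$ be $\pi_{3-i}$ or $\varphi$. Call two smooth fibres $F,F'$ of $\pi$ {\em transversal} if $\psi|_F$ and $\psi|_{F'}$ have no common branch point. Since the fibres of $\psi$ are reduced, each $F$ is transversal to all but $O(1)$ fibres. For transversal fibres, $F\times_{\PP^1}F'$ is a smooth ample curve of bounded genus in $F\times F'$.

\begin{lem}\label{equi}
Let $A_1,\ldots,A_J$, where $J\geq q^{3/10}$, be cosets of subgroups of indices $I_j\leq q^{1/5}$ in the sets of $\F_q$-points of distinct smooth fibres of $\pi$. For $s\in\PP^1(\F_q)$ put $\omega(s)=J^{-1}\sum_jI_j\,|A_j\cap\psi^{-1}(s)|$. Then
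$$\sum_s(\omega(s)-1)^2\ll q^{9/10}.$$
In particular, $\bigcup A_j$ meets all but $O(q^{9/10})$ fibres of $\psi$ over $\F_q$.
\end{lem}
{\em Proof.} We have $\sum\omega(s)=q+O(\sqrt q)$. Let $N_{jj'}$ be the number of pairs in $A_j\times A_{j'}$ with the same image under $\psi$. The Lang cover of $F\times F'$ stays geometrically connected over an ample curve. So for transversal fibres, Weil's bound for character sums gives $I_jI_{j'}N_{jj'}=q+O(q^{9/10})$. For the remaining $O(J)$ pairs this quantity is $O(q^{6/5})$. Hence $\sum\omega(s)^2=q+O(q^{9/10})$. $\Box$

\subsubsection*{Growth of orbits}

\begin{prop}\label{growth}
There is a constant $N_0$, independent of $\nu$, such that the following holds when $p$ is large in terms of $\nu$. Let $O\subset X(k)\setminus R$ be a $\Gamma$-orbit of size $N\geq N_0$, whose points generate $\F_q$ over $\F_v$, where $q\leq p^\nu$. Then, for $i=1$ or $i=2$, the orbit $O$ meets at least $q^{3/10}$ smooth fibres of $\pi_i$ with $n_t/|H_t|\leq q^{1/5}$.
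\end{prop}
{\em Proof.} Suppose that a fibre of $\pi_1$ contains $n$ points of $O$. They lie on $\gg n$ fibres of $\pi_2$. If $n$ is large, half of these have $|H_t|\gg n^{11/13}$ by Lemma \ref{count} (i). Thus every fibre of $\pi_1$ or $\pi_2$ contains $O(N^{13/24})$ points of $O$.

Put $\lambda=c(\log N)^2$ for a large constant $c$. There are numbers $M_1,M_2$ and a set $O'\subset O$ of at least $N/\lambda$ points, whose fibres under $\pi_i$ are smooth with $M_i\leq|H_t|<2M_i$. By symmetry assume $M:=M_1\geq M_2$. Both $\pi_i(O')$ have $O(M^{13/11})$ elements, so
$$N/\lambda\ll M^{26/11},\qquad M\ll N^{13/24}.$$
Call a $\Lambda_1$-orbit {\em rich} if it has at least $M/2\lambda$ points in $O'$. The rich orbits contain at least $N/2\lambda$ points of $O'$.

\smallskip

{\em A Frobenius relation.} Consider $c'M^{2/11}\lambda$ rich orbits in pairwise transversal fibres, where $c'$ is large. Their images under $\pi_2$ each contain $\gg M/\lambda$ elements of $\pi_2(O')$. By Cauchy--Schwarz, two of the images share $\gg M^{9/11}/\lambda^2$ elements. Let these two orbits lie in $F_t$ and $F_{t'}$, and consider
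$$f\colon C=F_t\times_{\PP^1}F_{t'}\longrightarrow F_t/H_t\times F_{t'}/H_{t'},$$
with the two orbits as the origins. The curve $C$ is numerically $16$ times the sum of the two rulings, so $f$ satisfies the degree conditions of Proposition \ref{step}. Since $9/11>4/5$, that proposition applies when $N_0$ is large.

Projecting to $F_t$, we obtain $1<P\ll M^{6/5}$ and an irreducible curve $D\subset F_t\times F_t^{(P)}$, finite of bounded degree over both factors, which contains $(x,x^P)$ for $n\gg M^{4/5}$ points $x$ of one $H_t$-orbit. These pairs lie in a coset of a group of order less than $2M$. If $D$ were ample, its stabiliser and its intersection with any distinct translate would have bounded size. Counting differences would then give $n^2\ll n+M$, which is false. So $D$ has genus one, and $j(t)$, $j(t)^P$ satisfy a modular equation of bounded level.

It follows that such an equation holds, for some $P$ as above, for all but $O(M^{2/11}\lambda)$ of the fibres containing a rich orbit. The exceptions carry $o(N/\lambda)$ points of $O$, and there are $O(\log N)$ possible values of $P$. So for one of them, a proportion $\gg(\log N)^{-3}$ of
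$$\widehat O=\{(x,x^P):x\in O\}\subset X_k\times X_k^{(P)}$$
lies on an irreducible threefold of bounded degree, on which $j(\pi_1(x))$ and $j^{(P)}(\pi_1(x'))$ satisfy a modular equation.

\smallskip

{\em An invariant subvariety.} The set $\widehat O$ is an orbit of the diagonal action of $\Gamma$. We use the escape argument of \cite{EMO}. Let $V$ be irreducible and contain a proportion $\delta$ of $\widehat O$. Let $\tau$ be an element of a fixed basis of $\Lambda_1$ or $\Lambda_2$, and suppose that no positive power of $\tau$ preserves $V$. Then for some $0<j\ll1/\delta$ the proper subset $V\cap\tau^jV$ contains a proportion $\gg\delta^2$ of $\widehat O$. By (\ref{eich}) and B\'ezout's theorem, its total degree is polynomially bounded in $\deg V$ and $1/\delta$. Replace $V$ by the component with most points.

After at most three steps we reach a subvariety $V$ of the threefold, invariant under subgroups $\Lambda_i'\subset\Lambda_i$ of finite index. It has degree $(\log N)^{O(1)}$ and contains $N/(\log N)^{O(1)}$ points of $\widehat O$. Its projections to the two factors are invariant, are not points, and are not $R$. So they are surjective.

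If $\dim V=3$, then the fibres of $V\to X_k$ give a covering family of curves on which $\pi_1\tau$ is constant for all $\tau\in\Lambda_2'$. This is impossible, since $\Lambda_2'$ does not fix $e_1$. Thus $V$ is a surface. Since $N\ll p^{2\nu}$, its degree over each factor is less than $p$. The branch curves are invariant, hence contained in $R$, so both degrees equal 1. Therefore $V$ is the graph of an isomorphism $\gamma$ commuting with $\Lambda_1'$ and $\Lambda_2'$.

By (\ref{eich}), $\gamma$ fixes $e_i$ and acts trivially on $\langle e_i,R\rangle^\perp\subset\NS(X)$ modulo $e_i$, for $i=1,2$. It also preserves $R$. So it fixes every class of $\NS(X)$, and Lemma \ref{twist} gives $\F_q\subset\F_P$. Hence $M\gg q^{5/6}$. The set $O'$ meets $\gg N^{11/24}/\lambda$ fibres of $\pi_1$, which is more than $q^{3/10}$ because $N\geq M$. Each of them has $n_t/|H_t|\ll q^{1/6}$. $\Box$

\subsubsection*{Proof of Theorem C}

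The points whose $\Gamma$-orbit has fewer than $N_0$ elements are fixed by one normal subgroup of finite index in $\Gamma$. The fixed locus of this finitely generated group is contained in $R\cup Z_1$, where $Z_1\subset X(\ov\Q)$ is finite and $\Gamma$-invariant. The same holds over $k$ for large $p$. Put
$$Z=\bigcap_{g\in G}g(R\cup Z_1).$$
This is a finite $G$-invariant set (compare \cite{CD}). Finitely many $g$ suffice to define it, so for large $p$ the same equality holds over $k$.

Let $\Omega=\Omega(v,q)$ be the set in Theorem C. Every $G$-orbit in $\Omega$ has a point outside $R\cup Z_1$. By Proposition \ref{growth} and Lemma \ref{equi}, it meets all but $O(q^{9/10})$ fibres of $\varphi$. By Lemma \ref{full} any two orbits meet a common full fibre, so they coincide. $\Box$

\section{Alternating groups}\label{alt}

Put $R^+=\Omega\cap(R\cup Z_1)$. We have $|\Omega|=q^2+O(q)$ and $|R^+|=q+O(\sqrt q)$. The action of $G$ on $\Omega$ commutes with ${\rm Gal}(\F_q/\F_v)$, so it need not be primitive. Fix a $G$-invariant partition of $\Omega$ into at least two {\em blocks}, such that $G$ acts primitively on the set $\ov\Omega$ of blocks. Let $b$ be the size of a block.

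\begin{prop}\label{blocks}
For $q\leq p^\nu$ and large $p$ the following statements hold.

\smallskip

{\rm (i)} Every $\Gamma$-orbit in $\Omega\setminus R^+$ has $\gg q^{8/5}$ points.

{\rm (ii)} The set $R^+$ is a union of blocks, and $b\ll q^{1/6}$.

{\rm (iii)} The image of $G$ in ${\rm Sym}(\ov\Omega)$ contains ${\rm Alt}(\ov\Omega)$.

{\rm (iv)} If a block meets a smooth fibre of $\varphi$ with $|H_t|\geq q^{3/4}$, then all smooth fibres of $\varphi$ that it meets have the same number of $\F_q$-points.
\end{prop}
{\em Proof.} (i) Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $R_k$. The index of $\Gamma_0\cap\Lambda_i$ in $\Lambda_i$ divides $q^3-q$. Call a smooth fibre of $\pi_i$ {\em good} if $\Gamma_0\cap\Lambda_i$ has at most $q^{1/5}$ orbits on its $\F_q$-points. The number of orbits is at most $\gcd(n_t,q^3-q)\,n_t/|H_t|$. By Lemma \ref{count} (i), (ii) and the divisor bound, all but $o(q)$ fibres satisfy $n_t/|H_t|\leq q^{0.19}$ and $\gcd(n_t,q^3-q)\leq q^{0.01}$. These fibres are good.

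Let $y\in\Omega\setminus R^+$. By Proposition \ref{growth} and Lemma \ref{equi}, the orbit $\Gamma y$ meets $q/2$ good fibres of, say, $\pi_2$. Choose a $(\Gamma_0\cap\Lambda_2)$-orbit in $\Gamma y$ on each of them, and apply Lemma \ref{equi} with $\psi=\pi_1$. The sum of $\omega$ over the fibres that are not good is $o(q)$. So one of the chosen orbits has half of its points on good fibres of $\pi_1$, and meets $\gg q^{4/5}$ of them. Using Lemma \ref{equi} again, and the normality of $\Gamma_0$, we obtain the following statement, which implies (i).

\smallskip

$(*)$ {\em The orbit $\Gamma_0y$ has $\gg q^{8/5}$ points, and one of its $\Gamma$-translates meets all but $O(q^{9/10})$ fibres of $\varphi$.}

\smallskip

(ii) A block that meets $R$ is $\Gamma_0$-invariant. Suppose that such a block $\BB$ is not contained in $R^+$. By $(*)$ we can assume that it meets all but $O(q^{9/10})$ fibres of $\varphi$. The index of its stabiliser in $\Lambda$ divides $n_t$ for each smooth fibre that it meets. By Lemmas \ref{count} (iii) and \ref{full} no prime divides all these numbers. So $\BB$ is $\Lambda$-invariant, and contains the $\F_q$-points of $\gg q$ full fibres.

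For $\gamma\in\Gamma$, the block $\gamma\BB$ is $\Gamma_0$-invariant of size $\gg q^2$, so it meets $\gg q$ good fibres of $\pi_1$. By Lemma \ref{equi} it meets one of those full fibres, so $\gamma\BB=\BB$. Thus $\BB$ is $G$-invariant, a contradiction.

In particular, $b\ll q$. The stabiliser in $\Gamma_0$ of a block meeting $R^+$ has bounded index, so by $(*)$ that block lies in $R^+$. Now take $x\in R\cap\Omega$ on a smooth fibre of $\varphi$. As $\Lambda$ has rank at least 12, some non-zero $\tau\in\Lambda$ of length $O(q^{1/12})$ fixes $x$. It preserves the block of $x$. Hence all but $O(1)$ points of this block lie in $R\cap R_\tau$, and
\begin{equation}\label{bsize}
b\leq(R.R_\tau)+O(1)\ll q^{1/6}.
\end{equation}

(iii) Choose $\ell_0$ such that each prime $\ell\geq\ell_0$ divides $n_t$ for at most $q/4$ fibres of $\varphi$. By Lemma \ref{count} (i), (ii), the number $|H_t|$ takes more than $q^{1/3}$ values on the smooth fibres that meet $R\cap\Omega$ and avoid $Z_1$. So one of these values has a prime factor $\ell\geq\ell_0$. Take $\tau\in\Lambda$ that acts non-trivially on this fibre and has $\ell$-power order on $X(\F_q)$. It moves a block out of $R^+$. It fixes more than two thirds of the points, hence more than two thirds of the blocks.

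By a theorem of Liebeck and Saxl \cite{LS}, a primitive group with such an element lies between ${\rm Alt}(m)^r$ and ${\rm Sym}(m)\wr{\rm Sym}(r)$, acting on $r$-tuples of $j$-element subsets of $\{1,\ldots,m\}$, where $j\leq m/2$. If $jr>1$, the product of Johnson graphs is a connected $G$-invariant graph on $\ov\Omega$, of valency $rj(m-j)\ll|\ov\Omega|^{1/2}$. The neighbours of a block in $R^+$ then contain $O(q\sqrt b)$ points altogether. These points have $\Gamma_0$-orbits of size $O(q\sqrt b)$, so they lie in $R^+$ by $(*)$. This contradicts connectedness. Thus $j=r=1$.

(iv) The stabiliser of the block in $\Lambda$ has index at least $|H_t|/b>4\sqrt q$. This index divides all the numbers in question, so they are equal by Hasse's bound. $\Box$

\section{Approximation}\label{approx}

We first choose the field $K$. Fix a prime $\ell>\max(3,|Z|)$. For $\psi\in\{\varphi,\varphi'\}$ take $R$ as the zero section, and let $\tau_\psi$ be the translation by $R_a$. Since $R_a\cap R=\emptyset$, it has no finite orbits on the smooth locus of a cuspidal fibre. On any other fibre a smooth point has at least $\ell$ preimages under multiplication by $\ell$. Hence there is an integer $j_\psi$ such that every $z\in Z$ that is a smooth point of its $\psi$-fibre can be written as
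\begin{equation}\label{escape}
z=\ell z',\qquad\tau_\psi^{j_\psi}(z')\notin Z.
\end{equation}
The sections $R_{na}$, $n\geq1$, meet $R$ in infinitely many points, and only finitely many of these are points of tangency \cite{UU}. Choose a transversal intersection point $x_0\notin Z\cup\Delta$, on a smooth fibre of $\varphi$.

Let $K\supset K_0$ be a number field over which our model is isomorphic to the given surface, and over which the following are defined: $x_0$, the points of $Z$, the points $z'$, the singular points of the fibres of $\varphi$, and their tangent directions. In particular, $R_K\cong\PP^1_K$.

Fix a finite extension $L$ of $K$ and put $\nu=[L:\Q]$. Implied constants may now depend on $L$. Let $S$ be the set of places of $L$ above a finite set of sufficiently large primes, all unramified in $L$. Let $U$ be the complement of the closure of $X(L)$ in $\prod_{w\in S}X(L_w)$. We must show that $U$ is empty, and we assume that it is not.

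The set $U$ is open and invariant under $\Aut(X)$. If a rational self-map of $X$ over $L$ is defined at $x=(x_w)$ and sends $x$ into $U$, then $x\in U$. By weak approximation on $\PP^1$, the set $U$ does not meet $\prod_wR(L_w)$.

\subsubsection*{Moving all places at once}

Let $x\in U$, and let $\bar x_w$ be the reduction of $x_w$. Call $w$ {\em trapped} if $\bar x_w\in Z$, and {\em free} otherwise. For free $w$ we have $\bar x_w\in\Omega_w=\Omega(v,q_w)$, where $v$ lies below $w$ and $\F_{q_w}\subset\F_w$. Two free places are {\em equivalent} if their sets $\ov\Omega_w$ are isomorphic $G$-sets. Such an isomorphism is unique, and we use it to identify these sets. Two equivalent places are {\em linked} if the two reductions lie in the same block.

\begin{lem}\label{move}
The class of a free place $w$ has $O(\sqrt{q_w})$ elements, and the identifications respect $R^+$. The group $G$ induces all of $\prod{\rm Alt}(\ov\Omega_w)$, with one factor for each class. So does the subgroup that fixes the trapped coordinates to any given precision.
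\end{lem}
{\em Proof.} By Proposition \ref{blocks} (i), (ii), the blocks in $R^+$ are those whose $\Gamma$-orbit has fewer than $|\ov\Omega_w|^{2/3}$ elements. So $|\Omega_w|/|R^+|=q_w+O(\sqrt{q_w})$ depends only on the class. Each value of $q_w$ comes from at most $\nu$ places, which proves the first statement.

A subdirect product of non-abelian simple groups is a product of diagonal subgroups. Apply this to the image of $[G,G]$. Isomorphisms of large alternating groups come from bijections, so two factors lie in the same diagonal only if the places are equivalent.

Finally, consider the finite group induced by $G$ on given infinitesimal neighbourhoods of the reduction of $Z$ in the models $X_{\O_w}$, for trapped $w$. Its composition factors are cyclic, or are sections of ${\rm Sym}(Z)$ or of some $\GL_2(\F_w)$. None is a large alternating group, so the kernel still induces the whole product. $\Box$

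\medskip

There are $\gg q_w^{5/6}$ blocks in $R^+$, many more than the size of a class. So we can move all free $\bar x_w$ onto $R$, avoiding any bounded number of points of $R$ at each place, while changing the trapped coordinates as little as we wish. We call this {\em parking}. We always park on smooth fibres of $\varphi$ and $\varphi'$ that avoid $Z\cup Z_1$, and away from $\Delta$. At one chosen place we can also require the block to belong to a given set of $q_w^{2/3}$ blocks in $R^+$. The action of $G$ changes neither the fields $\F_{q_w}$ nor the links.

\begin{lem}\label{free}
There is a point $x\in U$ for which all places are free.
\end{lem}
{\em Proof.} We want to use (\ref{escape}), which requires dividing all coordinates by $\ell$. Park the free places, and perturb $x$ so that each $x_w$ lies on smooth fibres of $\varphi$ and $\varphi'$. Let $T$ be the set of places where $\bar x_w$ is a singular point of a fibre of $\varphi$. Such a point lies on $\Delta$, and is a smooth point of its $\varphi'$-fibre since $(e.e')=2$.

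For $n\in\widehat\Z^\times$ define $\mu_n(x)=x+\frac{n-1}2(x-\iota x)$, using the profinite groups of local points of the fibres of $\varphi'$. This map and its inverse $\mu_{1/n}$ are pointwise limits of rational self-maps, so they preserve $U$. Free places remain free. We claim that $n$ can be chosen so that, for all $w\in T$, the point $x'=\mu_n(x_w)$ has $x'-\iota x'$ divisible by $\ell$ in its $\varphi$-fibre.

Let $w\in T$ lie above $p$. Near $\bar x_w$ the surface has an equation $y^2=\beta(s,t)$. Here $t$ and $s$ are parameters for $\varphi$ and $\varphi'$, the derivative $\partial\beta/\partial t$ is a unit, and $\beta(s,0)=\kappa s^m+\cdots$ with $\kappa$ a unit and $m\in\{2,3\}$. The map $\mu_n$ preserves this residue disc, so it does not change $T$. It fixes $s$ and sends $y$ to $n_py(1+O(y^2))$. Write $r\in\F_p^\times$ for the residue of $n_p$. We exclude the $O(1)$ values of $r$ for which the leading terms of $n_p^2y^2$ and $\kappa s^m$ cancel.

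If $m=2$, the $\varphi$-fibre through $x'$ is a Tate curve. To leading order, $\sqrt\kappa s+y$ is a coordinate on the annulus reducing to the node. Let $(\bar s,\bar y)\neq(0,0)$ be the reduction of the coordinates of $x_w$ divided by their largest common power of $p$. The Tate parameter of $x'-\iota x'$ is a unit, whose residue is, up to inversion,
$$\xi_w(r)=\frac{\sqrt\kappa\,\bar s+r\bar y}{\sqrt\kappa\,\bar s-r\bar y}.$$
If $m=3$, the fibre has additive reduction unless $\min(2\,{\rm ord}(y),3\,{\rm ord}(s))=6j$ for an integer $j$. In the additive case every point is divisible by $\ell$. Otherwise let $(\bar s,\bar y)$ be the reduction of $(s/p^{2j},y/p^{3j})$. The fibre has good reduction $y^2=\kappa s^3+r^2\bar y^2-\kappa\bar s^3$, and $x'-\iota x'$ reduces to $\xi_w(r)=2\cdot(\bar s,r\bar y)$.

In both cases it is enough that $\xi_w(r)$ be divisible by $\ell$ over $\F_w$. If $\bar s=0$ this holds, because $\xi_w(r)$ has order 2 or 3. If $\bar s\neq0$, then $\xi_w$ is a section of a smooth group scheme near $r=0$, and $\xi_w(0)$ is the identity. Division by $\ell$ defines a finite \'etale cover with a rational point above $r=0$. Take its Weil restriction to an open subset of the $r$-line over $\F_p$, and then the fibre product over all such $w$ above $p$. This cover has bounded degree and boundedly many branch points. Its component through the rational point is geometrically connected of bounded genus. Weil's bound now provides a suitable $r$ for each $p$, which proves the claim.

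Replace $x$ by $\mu_n(x)$. On the fibres of $\varphi$ we have $\iota(x)=c-x$ for a section $c$. After translating by $-\frac{\ell+1}2c$, the coordinates at $T$ are divisible by $\ell$. This is an open condition, so we can park the free places again without losing it.

Now divide $x$ by $\ell$ in the fibres of $\varphi$. Multiplication by $\ell$ is \'etale on the smooth locus. So we can keep the reductions at the free places, and use the points $z'$ of (\ref{escape}) at the trapped places outside $T$. After applying $\tau_\varphi^{j_\varphi}$, all places outside $T$ are free. At the places in $T$ the reductions are still singular points of fibres of $\varphi$, hence smooth points of fibres of $\varphi'$. Park again and apply (\ref{escape}) for $\varphi'$ in the same way. $\Box$

\begin{lem}\label{sep}
There is a point $x\in U$ for which all places are free, no two are linked, and $\F_{q_w}=\F_w$ for all $w$.
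\end{lem}
{\em Proof.} Fix a prime $\ell'\equiv1\bmod\nu!$. Start from Lemma \ref{free} and treat the places one at a time. Given $w$, let $\zeta\in\F_{\ell'}^\times$ have order $[\F_w:\F_{q_w}]$. By Lemma \ref{full} and Proposition \ref{blocks} (iv), there are $\gg q_w^{5/6}$ blocks in $R$ all of whose points lie on fibres of $\varphi$ where Frobenius has the eigenvalue $\zeta$ on $\ell'$-torsion. Park all places, with $\bar x_w$ in such a block.

Divide $x$ by $\ell'$, so that the new reduction at $w$ is a non-zero $\zeta$-eigenvector and the other reductions are unchanged. Now $\bar x_w$ generates $\F_w$. It lies outside $R^+$, while the other reductions lie on $R$, so $w$ is not linked to any place. The fields of the other places and the links among them are unchanged. $\Box$

\subsubsection*{Residue discs}

Fix $x$ as in Lemma \ref{sep}, and let $y=(y_w)$ range over the $G$-orbit of its reduction. By Lemma \ref{move} we can choose the block of every $y_w$ in any given set of $q_w^{2/3}$ blocks. Let $D_w\cong(p\O_w)^2$ be the residue disc of $y_w$, and let $T_w$ be the tangent space of the special fibre at $y_w$.

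Fix a prime $p$ below $S$. Consider families $(h_w)_{w|p}$ of $\O_w$-automorphisms of the formal completions of $X_{\O_w}$ at $y_w$. They act on $\prod_{w\in S}D_w$, trivially at the places not above $p$. Let $\HH_p(y)$ be the compact group of those families that preserve $U\cap\prod D_w$. An element $g\in G$ conjugates $\HH_p(y)$ to $\HH_p(gy)$. We use two kinds of elements.

\smallskip

(a) Let $\psi$ be an elliptic fibration with a zero section, such that for all $w\in S$ the point $y_w$ is a smooth point of its fibre, of order prime to $p$. Let $n\in\Z_p^\times$. Multiplications by integers that tend to $n$ in $\Z_p$, and to 1 at all other primes, converge to an element $h_{\psi,n}\in\HH_p(y)$. On $T_w$, for $w|p$, it has the eigenvalue $n$ along the fibre, and its other eigenvalue is 1.

(b) Let $\tau\in\Lambda$ fix all $y_w$, and let these lie on smooth fibres of $\varphi$. On each completion $\tau$ topologically generates a pro-$p_w$ group, where $p_w$ is the residue characteristic. So the restriction of $\tau$ to the places above $p$ belongs to $\HH_p(y)$.

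\begin{lem}\label{sl}
The image of $\HH_p(y)$ in $\prod_{w|p}\GL(T_w)$ contains $\prod_{w|p}\SL(T_w)$.
\end{lem}
{\em Proof.} We may change $y$ at each stage of the proof. Fix $w|p$. We first show that the image in $\GL(T_w)$ is absolutely irreducible and contains a transvection.

By Lemma \ref{count} and Proposition \ref{blocks} (iv), at each place $w'$ there are $\gg q_{w'}^{5/6}$ blocks in $R$ that lie on smooth fibres of $\varphi$ of order prime to $p$. Suppose that $q_w\geq p^2$. Ulmer and Voloch show that in characteristic $p$ there are only $O(p)$ points at which some $R_{na}$ with $p\nmid n$ is tangent to $R$. Indeed, apply \cite[\S2]{UV} over a fixed cover of the base on which $\varphi$ is semistable; for large $p$ the $j$-map is separable, the component groups have order prime to $p$, and $a$ is not divisible by $p$. Park all places in the above blocks, avoiding these $O(\sqrt{q_w})$ points at $w$.

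If $q_w=p$, move $y_w$ to the reduction of $x_0$ instead, using Theorem C. A fixed non-zero element of $\Lambda$ fixes $x_0$, so the blocks of $\Omega_w$ have bounded size by (\ref{bsize}). The stabiliser of $y_w$ thus has bounded index in the stabiliser of its block, and still induces the alternating groups on the remaining blocks. So we can park the other places as before, without moving $y_w$.

In both cases some multiple of $a$ fixes all coordinates of $y$ and meets $R$ transversally at $y_w$. By (b) we obtain a transvection of $T_w$, whose only eigenline is tangent to the fibre of $\varphi$. The eigenlines of $h_{\varphi',2}$ are tangent to $R$ and to the fibre of $\varphi'$. These three lines are distinct since $y_w\notin\Delta$. This proves irreducibility. By Dickson's theorem, the image in $\PGL(T_w)$ is conjugate to $\PSL_2(\F)$ or $\PGL_2(\F)$ for a subfield $\F\subset\F_w$.

Next, there are four fibrations $\psi_j=\varphi g_j$, with $g_j\in G$, whose tangent directions have a non-constant cross-ratio $\chi\in K_0(X)$. Otherwise the directions of all the $\varphi g$ would be constant in some birational trivialisation of $\PP(T_X)$, unique up to $\PGL_2(\ov\Q)$. The locus where it fails to be an isomorphism would be $G$-invariant, hence finite. Then $T_X\cong\LL\oplus\LL$ for a line bundle $\LL$, contradicting $c_1=0$ and $c_2=24$.

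By Lemma \ref{count} and Proposition \ref{blocks} (iv), at each $w\in S$ there are $\gg q_w^{11/6}$ blocks all of whose points lie on smooth fibres of order prime to $p$, for each $\psi_j$. Choose such blocks one place at a time. For $w|p$ discard the $O(q_w^{3/2})$ blocks containing a point at which the four directions are not distinct, or at which $\chi$ does not generate $\F_w$ over $\F_p$, or is conjugate over $\F_p$ to a value of $\chi$ on a block already chosen above $p$.

For the resulting $y$, all $h_{\psi_j,2}$ belong to $\HH_p(y)$. An element of $\PGL_2(\F)$ with ratio of eigenvalues 2 has its fixed points in $\PP^1(\F)$. So $\chi(y_w)\in\F$, and $\F=\F_w$. The commutator subgroup of $\HH_p(y)$ therefore maps onto each $\PSL(T_w)$.

If it did not map onto their product, there would be an equivariant semilinear isomorphism $\PP(T_w)\cong\PP(T_{w'})$ for some $w\neq w'$. It would preserve the multipliers $2^{\pm1}$ at the fixed points of $h_{\psi_j,2}$, and so would match the four directions. Then $\chi(y_w)$ and $\chi(y_{w'})$ would be conjugate, which we excluded. Since $\prod\SL(T_w)$ is perfect, the lemma follows. $\Box$

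\begin{lem}\label{disc}
If all $y_w$ lie on $R$, then every orbit of $\HH_p(y)$ on $\prod_{w|p}D_w$ meets $\prod_{w|p}R(L_w)$.
\end{lem}
{\em Proof.} On each disc use coordinates $(t,z)$, where $t$ is a parameter for $\varphi$ and $z$ is an odd parameter of the formal group. Then $R$ is given by $z=0$. Write $h_n=h_{\varphi,n}$.

The group acts by isometries, so it preserves the smallest ball containing the projection of the orbit to $D_w$. This ball is invariant under $h_{-1}$, so it has a centre on $R$. If it is a point, we can ignore $w$. Otherwise rescale it to $\O_w^2$, about a centre on $R$. The group now acts by power series that are affine modulo $p$, with the same linear parts as before. The reduction $\ov O\subset\prod\F_w^2$ of the orbit has at least two points in each projection.

By Lemma \ref{sl}, the translations in this affine group form the subgroup $\bigoplus_{w\in I}\F_w^2$, for some set of places $I$. Let $\eta$ be an element with linear part $-1$, and let $o$ be its fixed point. Commutators with $\eta$ are translations, so the whole group fixes $o_w$ for $w\notin I$. Hence
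$$\ov O=\prod_{w\in I}\F_w^2\times\prod_{w\notin I}(\F_w^2\setminus\{o_w\}).$$
This set meets $z=0$. It remains to show that the orbit is the full inverse image of $\ov O$.

For $i\geq1$ we have $h_{1+p^i}(t,z)\equiv(t,z)+p^i(0,z)\bmod p^{i+1}$. Let $\mathfrak g$ be the $\F_p$-span of the conjugates of the affine vector field $(0,z)$ on $\prod\F_w^2$. For each $\xi\in\mathfrak g$ and each $i\geq1$, a product of conjugates of $h_{1+p^i}$ is congruent to ${\rm id}+p^i\xi$ modulo $p^{i+1}$.

The linear parts of the elements of $\mathfrak g$ include each $\mathfrak{sl}_2(\F_w)$, because this is an irreducible $\F_p[\SL_2(\F_w)]$-module. Averaging under $\eta$, we see that $\mathfrak g$ contains each $\mathfrak{sl}_2(\F_w)$ centred at $o_w$. For $w\in I$ it also contains its translates. So the values of $\mathfrak g$ at any point of $\ov O$ fill $\prod\F_w^2$. The orbit is closed, and we conclude by successive approximation. $\Box$

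\subsubsection*{Proof of Theorem A}

Take $x\in U$ as in Lemma \ref{sep} and park all places. Apply Lemma \ref{disc} for each prime $p$ below $S$. Each application changes only the coordinates above $p$. We obtain a point of $U$ in $\prod_{w\in S}R(L_w)$, a contradiction. So $X(L)$ is dense in $\prod_{w\in S}X(L_w)$. The lower bound on the primes below $S$ depends only on $X$ and $L$, which proves the theorem. $\Box$

\subsubsection*{Proof of Corollary B}

A K3 surface of Picard rank 20 is determined by its oriented transcendental lattice, and there are finitely many of these of bounded discriminant. This gives (i). The transcendental lattice of the Kummer surface of $A$ is $T(A)(2)$, which gives (ii). A surface $X$ as in (iii) has an elliptic fibration with a section. An element of $\Br(X)$ of order $n$ defines a torsor, which is a K3 surface whose transcendental lattice has index $n$ in $T(X)$, see \cite{Hu}. It dominates $X$ by multiplication by $n$, and Theorem A applies to it for all large $n$. $\Box$

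\end{document}
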